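\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\eproof}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H^{n-1}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{corol}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Upper bounds for nodal sets on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove polynomial upper bounds for the nodal sets of harmonic functions, eigenfunctions and solutions of Schr\"odinger equations with $L^\infty$ potentials on $n$-dimensional Alexandrov spaces with curvature bounded below. In an almost Euclidean ball, the $(n-1)$-dimensional measure of the nodal set is bounded by a power of the doubling index, and all constants depend only on $n$. In particular, on every Alexandrov space nodal sets have Hausdorff dimension at most $n-1$. The proof is based on a Carleman estimate for discontinuous metrics whose oscillation is controlled by a convex function.
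\end{abstract}

\maketitle

\section{Introduction and statement of results}

In this paper we bound the size of nodal sets from above when the sectional curvature is bounded only from below. Let $(X,d)$ be a complete Alexandrov space of dimension $2\le n<\infty$ and curvature $\ge-1$ (see \cite{BGP}). Examples are complete Riemannian manifolds with sectional curvature $\ge -1$, their Gromov--Hausdorff limits, and convex hypersurfaces. We equip $X$ with the Hausdorff measure $\mathcal H^n$ and denote by $\Delta$ the Laplacian of the form $\int|\nabla u|^2$ (see \cite{KMS}). We consider real-valued functions $u\in W^{1,2}_{\rm loc}$ on an open subset of $X$ such that $\Delta u\in L^2_{\rm loc}$ and
\begin{equation}\label{1.1}
|\Delta u|\le\lambda^{3/2}|u|+\lambda^{1/2}|\nabla u|
\end{equation}
with a constant $\lambda\ge1$. Harmonic functions satisfy \eqref{1.1} with $\lambda=1$. Solutions of $(-\hbar^2\Delta+V)u=0$, where $V\in L^\infty$ and $0<\hbar\le1$, satisfy it with $\lambda=C\hbar^{-4/3}$; this includes the eigenfunctions of $\Delta$. Solutions of \eqref{1.1} are continuous, and we set $Z(u)=\{u=0\}$. The word rectifiable will mean countably $\Hm$-rectifiable.

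We call a ball $B(p,r)$, $r\le1$, {\it $\delta$-Euclidean} if its pointed Gromov--Hausdorff distance to the ball of radius $r$ in $\R^n$ is less than $\delta r$. We prove the following local estimate.

\begin{Theorem}\label{T1}
There are positive constants $\delta,c_0,C,\alpha$, depending only on $n$, with the following property. Let $u$ be a bounded solution of \eqref{1.1} in a $\delta$-Euclidean ball $B(p,r)$ such that
$$N:=\log\frac{\sup_{B(p,r)}|u|}{\sup_{B(p,c_0r)}|u|}<\infty .$$
Then $Z(u)\cap B(p,c_0r)$ is rectifiable and
\begin{equation}\label{1.2}
\Hm\big(Z(u)\cap B(p,c_0r)\big)\le Cr^{n-1}(\lambda+N)^\alpha .
\end{equation}
\end{Theorem}

The essential point is that $\delta$ does not depend on $N$ or $\lambda$. With this $\delta$, let $X_r$ be the set of centers of $\delta$-Euclidean balls of radius at least $r$, and let $X_0=\bigcup_{r>0}X_r$. The set $X_0$ is open and contains all regular points, that is, the points with tangent cone $\R^n$. Hence $X\setminus X_0$ has dimension at most $n-1$, and at most $n-2$ if $X$ has no boundary (see \cite{BGP}, \cite{OS}). Singular points may be dense in $X_0$.

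\begin{corol}\label{C1}
Let $u\not\equiv0$ satisfy \eqref{1.1} in a connected open set $\Omega\subset X$. Then $Z(u)\cap X_0$ is rectifiable and has locally finite $\Hm$-measure in $\Omega\cap X_0$. In particular, $Z(u)$ has Hausdorff dimension at most $n-1$.
\end{corol}

On compact spaces the doubling index $N$ can be eliminated.

\begin{Theorem}\label{T2}
Suppose that ${\rm diam}\,X\le D$ and $\mathcal H^n(X)\ge v>0$, and let $u\not\equiv0$ satisfy \eqref{1.1} on $X$. Then, with $C$ and $\alpha'$ depending only on $n,D,v$,
\begin{equation}\label{1.3}
\Hm(Z(u)\cap X_r)\le C(\lambda/r)^{\alpha'},\qquad 0<r\le1 .
\end{equation}
If $X=X_0$, then for every non-empty open set $\omega\subset X$ we have
\begin{equation}\label{1.4}
\Hm(Z(u))\le C_X\lambda^\alpha,\qquad \sup_X|u|\le e^{C_{X,\omega}\lambda}\sup_\omega|u| .
\end{equation}
\end{Theorem}

The condition $X=X_0$ holds for closed convex hypersurfaces of class $C^1$. It also holds for all $X$ which are close enough, in the Gromov--Hausdorff sense, to a given closed Riemannian $n$-manifold. We do not prove that the nodal measure is finite near $X\setminus X_0$, and our exponents are not explicit.

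For eigenfunctions with eigenvalue $\hbar^{-2}$ on a closed manifold, Yau conjectured the bound $\Hm(Z(u))\le C\hbar^{-1}$. It was proved for analytic metrics in \cite{DF}, and smooth counterexamples are given in the recent preprints \cite{OA}. For smooth metrics an exponential bound was obtained in \cite{HS} and a polynomial one by Logunov \cite{L}. The preprint \cite{Sh} studies the best exponent, and its upper bound covers Lipschitz metrics. Below Lipschitz regularity there is no general theory, since solutions of equations with H\"older coefficients may vanish on open sets when $n\ge 3$ (see \cite{M}). The metric tensor of an Alexandrov space is only of bounded variation \cite{Pe}, and it need not be continuous on any open set.

Lower bounds for nodal sets on singular spaces were proved in \cite{CF}. An upper bound requires unique continuation. Deng and Zhao \cite{DZ} established weak unique continuation in dimension two and described the problem as a long-standing one, with little known even for Alexandrov spaces. Corollary \ref{C1} gives unique continuation in all dimensions from every set of Hausdorff dimension greater than $n-1$, and this threshold is optimal. Nodal estimates for harmonic functions on non-collapsed manifolds with a lower Ricci bound, based on a frequency function, were announced in \cite{J}. We have not seen their precise hypotheses.

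The proof is organized as follows. In Section 2 we use Perelman's construction \cite{Pe} to find coordinates and a convex function $F$ which controls the metric. We show that if $F$ is affine up to an error $h$ on a convex set, however long and thin, then lengths in this set are Euclidean up to $O(h)$. In Section 3 we deduce that on such a set the Laplacian is a small perturbation of an operator with constant coefficients. The norms are those of H\"ormander \cite[Chapter 10]{H}, and are anisotropic versions of the ones in \cite{HT}. In Section 4 we obtain a Carleman estimate by choosing a linear weight which concentrates the solution on one such set. The idea of adapting a linear weight to the solution, as well as the use of an inversion in Section 5, is due to Wolff \cite{W}.

In Section 6 we follow Logunov's scheme \cite{L}, with compactness versions of his simplex and hyperplane lemmas. Cubes with bounded doubling index are treated as in \cite{HHL}, except that we replace $C^1$ estimates, which fail here, by an integration by parts in the spirit of \cite{Do}. In Section 7 we propagate the local estimates along chains of balls. On smooth compact manifolds this was done in \cite{LR}, and in \cite[Theorem 2.1]{V} for $L^\infty$ potentials, with the same factor $\exp(C\hbar^{-4/3})$ as in \eqref{1.4}.

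\section{Construction of the coordinates and of the convex function}

We write $B_r=\{x\in\R^n:|x|<r\}$. Let $S\subset\R^n$ be a convex set, symmetric about a point $o$. We denote by $tS$ its dilate about $o$. We say that $S$ is {\it $h$-flat} for a convex function $F$ if
$$F(o+v)+F(o-v)-2F(o)\le h\quad\mbox{whenever }o+v\in S .$$
In this case $0\le F-l\le h$ on $S$ for every affine function $l$ supporting $F$ at $o$.

Recall from \cite{OS}, \cite{KMS} that in a chart given by distance functions there is a measurable Riemannian metric $g$. It induces the measure and the Dirichlet form of $X$, and $d(x,x+v)=|v|_{g(x)}+o(|v|)$ for almost every $x$. The gradient of $d(q,\cdot)$ is almost everywhere the unit vector opposite to the direction of $q$. We always evaluate $g$ and gradients outside a fixed null set. Put $J=n(n+1)/2$.

\begin{prop}\label{P2}
For every $\varepsilon>0$ there are $\delta,r_0>0$, depending only on $n$ and $\varepsilon$, with the following property. If $B(p,1)$ is $\delta$-Euclidean, there is a $2$-bi-Lipschitz chart from a neighbourhood of $p$ in $B(p,1)$ onto $B_{r_0}$, sending $p$ to $0$, and there are functions $F$ and $H=(H_1,\dots,H_J)$ on $B_{r_0}$ such that:

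{\rm (i)} $F-|x|^2$ and $F\pm H_\nu$ are convex, and $|\nabla F|+|\nabla H|\le\varepsilon$;

{\rm (ii)} $g=G(\nabla H)$, where $G$ is a smooth map depending only on $n$, and $G(0)=I$;

{\rm (iii)} if $S\subset B_{r_0}$ is $h$-flat for $F$ and has center $o$, then
$$\big||v|_{g(x)}-|v|_{g(y)}\big|\le C(n)h\quad\mbox{for }x,\ y,\ o+v\in S/4 .$$
\end{prop}

{\it Proof.} We take $\delta=r_0=r$ and write $o(1)$ for quantities which tend to zero with $r$, uniformly in $X$. Let $\xi_1,\dots,\xi_J$ be the vectors $e_1,\dots,e_n$, followed by $(e_i+e_j)/\sqrt2$, $i<j$. Choose points $q_\nu^\pm\in X$ corresponding to $\pm\sqrt r\,\xi_\nu$ and set $d_\nu^\pm=d(q_\nu^\pm,\cdot)$.

At any point of $B(p,10r)$ the comparison angles between the points $q^\pm_\nu$ equal the angles between the vectors $\pm\xi_\nu$ up to $o(1)$. The true angles are not smaller than the comparison angles, and the three angles between three directions add up to at most $2\pi$. Since the points come in almost opposite pairs, the true angles also equal the Euclidean ones up to $o(1)$. By \cite[Theorem 9.4]{BGP}, the functions $x_i=d_i^+(p)-d_i^+$, $i\le n$, give a $(1+o(1))$-bi-Lipschitz map of $B(p,10r)$ onto an open set, which contains $B_{9r}$. In these coordinates $g=I+o(1)$ and $\nabla d_\nu^\pm=\mp\xi_\nu+o(1)$. Hence the functions
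$$H_\nu=d_\nu^++\xi_\nu\cdot x,\qquad F_0=-\sum_\nu(d_\nu^++d_\nu^-)$$
have gradients $o(1)$. The eikonal equations $g^{-1}(\nabla H_\nu-\xi_\nu,\nabla H_\nu-\xi_\nu)=1$ form a linear system for $g^{-1}$. The tensors $\xi_\nu\otimes\xi_\nu$ are a basis of the symmetric matrices, so this system is uniquely solvable, and (ii) follows.

Let $x,y\in B_r$. Let $\gamma$ be a minimizing geodesic and $\sigma$ the coordinate segment from $x$ to $y$, both with constant speed on $[0,1]$. Write
$$[f]_\gamma(t)=(1-t)f(x)+tf(y)-f(\gamma(t)),$$
and define $[f]_\sigma$ in the same way. Semiconcavity of distance functions gives $[-d_\nu^\pm]_\gamma\ge-\mu[\,|\cdot|^2]_\sigma$ with $\mu=Cr^{-1/2}$. Therefore
$$\sum_{\nu,\pm}\big|[d_\nu^\pm]_\gamma\big|\le Y:=[F_0]_\gamma+4J\mu[\,|\cdot|^2]_\sigma .$$
In particular $|\gamma(t)-\sigma(t)|\le Y$. Put $F_1=F_0+4J\mu|x|^2$. Since $|\nabla F_0|\le1/2$, we get $Y\le[F_1]_\sigma+Y/2$. Also $|[H_\nu]_\sigma|=|[d^+_\nu]_\sigma|\le3Y$. Thus $F=6F_1+|x|^2$ satisfies (i) for small $r$, and
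\begin{equation}\label{2.1}
d(\gamma(t),\sigma(t))\le[F]_\sigma(t).
\end{equation}

Now let $S$ be $h$-flat. The right-hand side of \eqref{2.1} is at most $h$ for segments in $S$. If $x\pm v\in S$ and $\sigma(t)=x+tv$, convexity gives $[F]_\sigma(t)\le t(F(x+v)+F(x-v)-2F(x))\le2th$. Since $d(x,\gamma(t))=t\,d(x,x+v)$, dividing by $t$ and letting $t\to0$ we obtain
\begin{equation}\label{2.2}
\big|d(x,x+v)-|v|_{g(x)}\big|\le2h .
\end{equation}
Let $x,y,v$ be as in (iii) and consider the triangle with vertices $2x-y$, $y$, $y+v$. By \eqref{2.1}, the midpoints $m,m'$ of the two sides issuing from $2x-y$ lie within distance $h$ of $x$ and $x+v/2$. Convexity of $F-|x|^2$ gives $({\rm diam}\,S)^2\le2h$. Triangle comparison then yields $d(m,m')\ge\frac12(1-Ch)\,d(y,y+v)$. By \eqref{2.2} we get $|v|_{g(x)}\ge|v|_{g(y)}-Ch$. Exchanging $x$ and $y$ proves (iii).
\eproof

We refer to a chart with properties (i)--(iii) as an {\it $\varepsilon$-chart}. These properties are preserved when $r_0$ is decreased.

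\section{Estimates on flat ellipsoids}

In this section and the next one, $g$ is a measurable metric on a ball $B=B_\rho$, $\rho\le1$. We assume that there are functions $F$, $H$ and constants $C_0$, $\varepsilon$ such that
\begin{gather}
F-\varepsilon|x|^2\mbox{ and }F\pm H_\nu\mbox{ are convex},\qquad|\nabla F|+|\nabla H|\le C_0\varepsilon,\label{3.1}\\
g(x)=G(x,\nabla H(x)),\qquad G(x,0)=I,\label{3.2}
\end{gather}
where $G$ has $C^2$ norm at most $C_0$ on $B\times\{|P|\le1/C_0\}$. We also assume that for every ellipsoid $E\subset B$ with center $o$ which is $h$-flat for $F$,
\begin{equation}\label{3.3}
\big||v|_{g(x)}-|v|_{g(y)}\big|\le C_0h\quad\mbox{for }x,\ y,\ o+v\in E/4 .
\end{equation}
The constants in $\lesssim$ depend only on $n$ and $C_0$. The number $\varepsilon$ is small in terms of $n$ and $C_0$, so that $A=(\det g)^{1/2}g^{-1}$ is close to $I$. All functions are real-valued.

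Let $E\subset B$ be an ellipsoid with center $o$ and semi-axes $\ell_1\le\dots\le\ell_n$. Let $E^\circ=\{\omega:|\omega\cdot(x-o)|\le1\mbox{ on }E\}$, and choose a point $x_E\in E/16$. For $k\in\R^n$ put $\zeta=\xi+ik$ and
$$p(\xi)=A(x_E)\zeta\cdot\zeta,\qquad W(\xi)=\sup_{\omega\in E^\circ}|p(\xi+\omega)|,\qquad\|v\|_{E,k}^2=\int W|\widehat v|^2d\xi .$$
We abbreviate this norm to $\|v\|$ and denote the $L^2$ norm by $\|v\|_2$.

The supremum of a quadratic polynomial over a complex ball of radius $R\ge1$ is $\lesssim R^2$ times its supremum over the concentric real unit ball. Hence $W$ changes by a factor $O(R^2)$ at most when $\xi$ or $k$ is shifted by an element of $RE^\circ$. Let $z$ denote affine coordinates in which $E$ is the unit ball. It follows that
\begin{equation}\label{3.4}
\|\phi(z)v\|\lesssim\|v\|\int(1+|\theta|)|\widehat\phi(\theta)|\,d\theta .
\end{equation}
All cut-off functions in this section are fixed functions of $z$. Set
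$$D^\pm=\nabla\pm k,\qquad\mathcal B(v,w)=\int AD^-v\cdot D^+w\,dx .$$

\begin{prop}\label{P3}
There is $\eta_0=\eta_0(n,C_0)>0$ such that the following holds if $E$ is $h$-flat and $\eta:=h(|k|+\ell_1^{-1})\le\eta_0$.

{\rm (a)} If $v,w\in H^1(\R^n)$ and ${\rm supp}\,w\subset E/8$, then $|\mathcal B(v,w)|\lesssim\|v\|\|w\|$.

{\rm (b)} If $v\in H^1$ and ${\rm supp}\,v\subset E/16$, there is $w$ supported in $E/8$ such that $\|w\|=1$ and $\|v\|\lesssim|\mathcal B(v,w)|$.

{\rm (c)} Replacing $x_E$ by another point of $E/4$ changes $W$ by at most a factor $2$.
\end{prop}

For the proof we make an affine change of variables of bounded distortion, after which $A(x_E)=I$ and $E=\{\sum x_i^2/\ell_i^2<1\}$. The semi-axes and $|k|$ change by bounded factors, and $A$ remains a scalar multiple of $g^{-1}$. Put
$$a_i=h/\ell_i,\qquad|\xi|_*^2=\sum\xi_i^2/\ell_i^2,\qquad m_0=\ell_1^{-2}+|k|_*,\qquad m(\xi)=m_0+|\xi|_* .$$
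Expanding $p(\xi+\omega)$ in $\omega$ shows that $W$ is comparable to $|p|+m$. We have $|\zeta|^2\le|p|+2|k|^2$ and $m\ge\ell_1^{-2}+|k|/\ell_n$. Consequently
\begin{equation}\label{3.5}
a_1^2|\zeta|^2\lesssim\eta^2W,\qquad a_n|\zeta|^2\lesssim\eta W,\qquad|\zeta|^2\lesssim W\ \mbox{ if }|\xi|>2|k| .
\end{equation}
We need three lemmas. The first is a form of H\"ormander's inequality.

\begin{lemma}\label{L32}
If $v\in H^1$ is supported in $E$, then $\|v\|^2\lesssim\int W^{-1}|p\widehat v|^2d\xi$.
\end{lemma}

{\it Proof.} We work in the coordinates $z$. Given a real frequency $\theta$, there is a real unit vector $e$ such that the polynomial $\varsigma\mapsto p(\theta+\varsigma e)$ has a coefficient of modulus $\gtrsim W(\theta)$. This polynomial has at most two roots, so its modulus is $\gtrsim W(\theta)$ on some circle $|\varsigma|=t\le1$. The function $p\widehat v$ is the Fourier transform of a distribution supported in the unit ball. The maximum principle therefore gives, for every $j$,
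$$W(\theta)|\widehat v(\theta)|\lesssim\max_{|\varsigma|\le1}|(p\widehat v)(\theta+\varsigma e)|\le C_j\int(1+|\theta'|)^{-j}|(p\widehat v)(\theta-\theta')|\,d\theta' .$$
We divide by $W(\theta)^{1/2}$, use $W(\theta-\theta')\lesssim(1+|\theta'|)^2W(\theta)$ and apply Young's inequality.
\eproof

\begin{lemma}\label{L33}
On $E/4$ we have $A=I+A_1+A_2$ with $|A_2|\lesssim a_1^2+a_n$. The symmetric matrix $A_1$ has the two representations
\begin{gather}
A_1=\sum_l\partial_l\Gamma_l,\qquad|\Gamma_l|\lesssim h,\quad|\partial_i\Gamma_l|\lesssim a_i,\quad|\partial_i\partial_j\Gamma_l|\lesssim\Delta_0F,\label{3.6}\\
A_1=sI+\gamma,\qquad|s|\lesssim a_1,\quad|\gamma_{ij}|\lesssim a_i+a_j+a_1^2 .\label{3.7}
\end{gather}
Here $\Delta_0$ is the Euclidean Laplacian, and the last inequality in \eqref{3.6} is between measures.
\end{lemma}

{\it Proof.} The functions $F\pm H_\nu$ are convex and their sum is $2F$, so $E$ is $2h$-flat for both. Thus, after subtraction of affine functions, $F$ and $H_\nu$ are $O(h)$ on $E$ and their $i$-th derivatives are $O(a_i)$ on $E/2$. Moreover $|\partial_i\partial_jH_\nu|\lesssim\Delta_0F$.

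By \eqref{3.2} we can write $A=\mathcal A(x,\nabla H)$ with $\mathcal A(x,0)$ constant. Freezing the first argument at $x_E$ produces an error $O(\varepsilon\ell_n)$. This is $O(a_n)$, because \eqref{3.1} gives $\varepsilon\ell_n^2\lesssim h$. Linearizing in the second argument at $\nabla H(x_E)$ produces an error $O(a_1^2)$. We let $A_1$ be the linear term. Then \eqref{3.6} holds, each $\Gamma_l$ being a combination, with bounded constant coefficients, of the functions $H_\nu$ minus their tangent affine functions at $x_E$.

Next, apply \eqref{3.3} to the vectors $v=(\ell_ie_i\pm\ell_je_j)/10$ and polarize. We get $\ell_i\ell_j|g_{ij}(x)-g_{ij}(x_E)|\lesssim h(\ell_i+\ell_j)$, that is, $|g_{ij}(x)-g_{ij}(x_E)|\lesssim a_i+a_j$. The matrix $g(x_E)$ is scalar. Expanding $(\det g)^{1/2}g^{-1}$ to first order and subtracting $A_2$ gives \eqref{3.7}.
\eproof

Fix $\chi\in C_0^\infty(E/4)$ equal to $1$ on $E/8$, and define the measures $b_j=\sum_i\partial_i(\chi A_1^{ij})$. Let $M,M'$ run over $m_0,2m_0,4m_0,\dots$. Put $\Sigma_{m_0}=\{|\xi|_*\le m_0\}$ and $\Sigma_M=\{M/2<|\xi|_*\le M\}$ for $M>m_0$.

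\begin{lemma}\label{L34}
Let $M\le M'$ and let $f,w\in L^2$ have Fourier transforms supported in $\Sigma_M$ and $\Sigma_{M'}$, respectively. Then
$$\Big|\int fw\,db_j\Big|\lesssim h(M/M')^{1/7}\|f\|\|w\| .$$
\end{lemma}

{\it Proof.} Let $0\le\chi_1\in C_0^\infty(E/2)$ be equal to $1$ on $E/4$. By \eqref{3.6}, $|b_j|\lesssim\chi_1\Delta_0F+h\ell_1^{-2}dx$. Subtracting an affine function from $F$ and integrating by parts, we get
$$\int\chi_1f^2\,d(\Delta_0F)\lesssim\sum_ia_i\left(\ell_i^{-1}\|f\|_2^2+\|f\|_2\|\partial_if\|_2\right)\lesssim hM\|f\|_2^2 .$$
The same holds for $w$, with $M'$ in place of $M$. Thus
\begin{equation}\label{3.8}
\Big|\int fw\,db_j\Big|\lesssim h(MM')^{1/2}\|f\|_2\|w\|_2\lesssim h\|f\|\|w\| .
\end{equation}
So we may assume that $R:=M'/M\ge16$.

Put $L=R^{1/3}M'$, and split $f$ and $w$ in frequency according to whether $|p|\le L$ or $|p|>L$. By the first inequality in \eqref{3.8}, the terms containing a part with $|p|>L$ are $\lesssim hR^{-1/6}\|f\|\|w\|$. Hence we may assume that $|p|\le L$ on both spectra.

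By \eqref{3.6}, $b_j$ is the sum of a function of size $O(h\ell_1^{-2})=O(hM)$ and of terms $\partial_i\partial_l\Gamma$, where $\Gamma$ is an entry of $\chi\Gamma_l$. The spectrum of $fw$ lies in $\{M'/4\le|\xi|_*\le2M'\}$. So we may replace $\Gamma$ by $\Gamma'=\mathcal Q\Gamma$, where the multiplier $\mathcal Q$ is a fixed smooth function of $|\xi|_*/M'$, equal to $1$ on $[1/4,2]$ and supported in $[1/8,4]$. In the variables $\xi_i/(M'\ell_i)$ this is a standard Littlewood--Paley multiplier, and therefore
\begin{equation}\label{3.9}
|\partial_\nu\Gamma'|\lesssim a_\nu,\qquad|\Gamma'|\lesssim\sum_\nu\frac{a_\nu}{M'\ell_\nu}\lesssim\frac hR .
\end{equation}
We claim that
\begin{equation}\label{3.10}
\partial_i\partial_l\Gamma'=\Delta_0\Theta+O(hM),\qquad|\Theta|\lesssim\frac{h\log R}R,\qquad|\partial_\nu\Theta|\lesssim a_\nu\log R .
\end{equation}

Let $P_\mu$, $\mu\in2^{\mathbb Z}$, be the isotropic Littlewood--Paley projections, with spectra in $\{\mu/2\le|\xi|\le2\mu\}$. Let $\mathcal I$ be the set of those $\mu$ for which $M\ell_\nu\le\mu\le16\sqrt nM'\ell_\nu$ for some $\nu$. It has $O(\log R)$ elements. The operators $\Delta_0^{-1}\partial_i\partial_lP_\mu$ are uniformly bounded on $L^\infty$. By \eqref{3.9}, the function
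$$\Theta=\sum_{\mu\in\mathcal I}\Delta_0^{-1}\partial_i\partial_lP_\mu\Gamma'$$
satisfies the two bounds in \eqref{3.10}. For $\mu\notin\mathcal I$, call an index $\nu$ long if $\mu<M\ell_\nu$. For the other indices we have $|\xi_\nu|\le4M'\ell_\nu<\mu/(4\sqrt n)$ on the spectrum of $P_\mu\Gamma'$. So on this spectrum the long components of $\xi$ form a vector $\xi''$ with $|\xi''|\ge\mu/4$. Inserting $1=\sum_{\nu\ \rm long}\xi_\nu^2/|\xi''|^2$ we obtain
$$|\partial_i\partial_lP_\mu\Gamma'|\lesssim\mu\sum_{\nu\ \rm long}\sup|\partial_\nu\Gamma'|\lesssim\sum_{\nu:\ \mu<M\ell_\nu}h\mu/\ell_\nu .$$
The sum over $\mu$ is $O(hM)$, which proves \eqref{3.10}.

Let $P^\pm=D^\pm\cdot D^\pm$. Both operators have symbols of modulus $|p|$. Integration by parts gives
$$\int(\Delta_0\Theta)fw=\int\Theta\,(fP^+w-wP^-f)-2\int(\nabla\Theta\cdot D^-f)\,w .$$
Together with \eqref{3.10} this yields
$$\Big|\int fw\,db_j\Big|\lesssim h\log R\,\Big(\frac LR+M\Big)\|f\|_2\|w\|_2\lesssim hR^{-1/6}\log R\,\|f\|\|w\| .$$
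\eproof

{\it Proof of Proposition \ref{P3}.} Let $\mathcal B_0$, $\mathcal B_1$, $\mathcal B_2$ be the forms obtained from $\mathcal B$ on replacing $A$ by $I$, $\chi A_1$, $\chi A_2$. We first show that
\begin{equation}\label{3.11}
|\mathcal B_1(v,w)|+|\mathcal B_2(v,w)|\lesssim\eta\|v\|\|w\|,\qquad v,w\in H^1(\R^n).
\end{equation}
For $\mathcal B_2$ this follows from \eqref{3.5}. Since $|A_1|\lesssim a_1$, it also follows from \eqref{3.5} for $\mathcal B_1$ if $v$ or $w$ has spectrum in $\{|\xi|>2|k|\}$.

Suppose then that both spectra lie in $\{|\xi|\le2|k|\}$, where $|\zeta|\lesssim|k|$. Decompose $v=\sum v_M$ and $w=\sum w_{M'}$ according to the sets $\Sigma_M$. For $M\le M'$ we integrate by parts:
$$-\mathcal B_1(v_M,w_{M'})=\int\chi\Big(sP^-v_M+\sum_{i,j}\gamma_{ij}D_i^-D_j^-v_M\Big)w_{M'}+\sum_j\int(D_j^-v_M)w_{M'}\,db_j .$$
By \eqref{3.7}, the expression in brackets has $L^2(E/4)$ norm
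$$\lesssim a_1|k|\|v_M\|+\eta M\|v_M\|_2\lesssim\eta M^{1/2}\|v_M\| .$$
We apply Lemma \ref{L34} to the last sum, using $\|D^-_jv_M\|\lesssim|k|\|v_M\|$. The result is
$$|\mathcal B_1(v_M,w_{M'})|\lesssim\eta(M/M')^{1/7}\|v_M\|\|w_{M'}\| .$$
For $M>M'$ we exchange $v$ with $w$ and $k$ with $-k$, which does not change the norm. Summation by Schur's test proves \eqref{3.11}.

The form $\mathcal B_0(v,w)$ is a constant multiple of $\int p\,\widehat v\,\overline{\widehat w}$, so (a) follows from \eqref{3.11}. For (b), let $v\ne0$ and $\widehat w_0=W^{-1}p\widehat v$. Lemma \ref{L32} gives $\mathcal B_0(v,w_0)\gtrsim\|v\|\|w_0\|$. Multiply $w_0$ by a function in $C_0^\infty(E/8)$ equal to $1$ on $E/12$. This does not change $\mathcal B_0(v,w_0)$, and by \eqref{3.4} it increases the norm by a bounded factor at most. Now (b) follows from \eqref{3.11} if $\eta_0$ is small.

Finally, \eqref{3.5} and \eqref{3.7} give $|(A(x)-I)\zeta\cdot\zeta|\lesssim\eta W(\xi)$ for $x\in E/4$; for $|\xi|\le2|k|$ we use here $\sum a_i|\zeta_i||\zeta|\lesssim\eta m$. Taking suprema over $\xi+E^\circ$ proves (c).
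\eproof

\section{Carleman estimates}

We keep the assumptions \eqref{3.1}--\eqref{3.3}.

\begin{Theorem}\label{T4}
There is $\Lambda=\Lambda(n,C_0)$ with the following property. Let $\psi$ be a function on $B$ such that $\psi-\Lambda F$ is convex and $|\nabla\psi-e_n|\le1/2$. Let $U\in H^1$ be supported in $B/2$ and satisfy
$$\dv(A\nabla U)=f_0+f_1+\dv f_2,\qquad|f_0|\le\lambda^{3/2}|U|+\lambda^{1/2}|\nabla U|,$$
with $f_1,f_2\in L^2(B)$ and $\lambda\ge1$. Then for $\tau\ge C\lambda$ we have
\begin{equation}\label{4.1}
\|e^{\tau\psi}U\|_2+\|e^{\tau\psi}\nabla U\|_2\le\tau^C\left(\|e^{\tau\psi}f_1\|_2+\|e^{\tau\psi}f_2\|_2\right),
\end{equation}
where $C$ depends only on $n,C_0,\varepsilon,\rho$.
\end{Theorem}

{\it Proof.} We will choose large constants $R$, $K$, $\Lambda$, in this order, depending only on $n$ and $C_0$. The constants in $\lesssim$ do not depend on them. For $k\in\R^n$ set
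$$\Pi(k)=K\log\int_Be^{(k\cdot x-\tau\psi)/K}dx,\qquad d\nu_k=e^{(k\cdot x-\tau\psi-\Pi(k))/K}\,1_B\,dx .$$
The measure $\nu_k$ is a log-concave probability measure. Recall that a log-concave probability density with mean zero and identity covariance is at least $c(n)$ on the ball of radius $c(n)$ and at most $C(n)e^{-c(n)|x|}$ everywhere (see \cite[Section 5]{LV}). Let $E_k$ be the ellipsoid which corresponds to this ball under the affine map normalizing $\nu_k$. Then $E_k\subset B$, and $\tau\psi/K$ differs from an affine function by $O(1)$ on $E_k$. Hence $E_k$ is $h$-flat for $F$, with
\begin{equation}\label{4.2}
h\lesssim\frac K{\Lambda\tau},\qquad\varepsilon\ell_n^2\lesssim h,\qquad\ell_1^{-1}\lesssim\tau+|k| .
\end{equation}
To see the last bound, note that the density of $\nu_k$ varies by a bounded factor on the intersection of $B$ with any ball of radius $(\tau+|k|)^{-1}$ centered in $B$. So a slab of width $t$ has measure $\lesssim t(\tau+|k|)$, and Chebyshev's inequality bounds the covariance from below.

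{\it Choice of $k$.} Let $\mathcal Z$ be the left-hand side of \eqref{4.1}. We may suppose that $\mathcal Z\neq0$. Put
$$\mathcal J(k)=e^{-\Pi(k)}\|e^{k\cdot x}U\|_{E_k,k},\qquad S(k)=\sup_B(k\cdot x-\tau\psi).$$
Up to factors $(\tau+|k|)^{\pm C}$, the number $e^{\Pi(k)}$ equals $e^{S(k)}$. By \eqref{4.2}, up to such factors $\mathcal J(k)$ equals $\|e^{k\cdot x-S(k)}(|U|+|\nabla U|)\|_2$. If $k$ is a subgradient of $\tau\psi$ at a point, then $k\cdot x-S(k)=\tau\psi+O(1)$ within distance $1/\tau$ of that point. Covering $B/2$ by such balls we get
\begin{equation}\label{4.3}
\mathcal Z\le\tau^C\sup_k\mathcal J(k).
\end{equation}
On the other hand, moving from $x\in B/2$ by $\rho/2$ in the direction of $k-\tau e_n$ increases $k\cdot x-\tau\psi$ by at least $\frac\rho2(|k-\tau e_n|-\frac\tau2)$. Therefore
$$\mathcal J(k)\le(\tau+|k|)^C\exp\Big(-\frac\rho2\Big(|k-\tau e_n|-\frac\tau2\Big)\Big)\mathcal Z .$$
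So $\mathcal J$ is bounded, and we can fix $k$ with $\mathcal J(k)\ge\frac12\sup\mathcal J$. For large $\tau$ the last two inequalities force $\tau/4\le|k|\le2\tau$. By \eqref{4.2} we have $\eta\lesssim K/\Lambda$, so Proposition \ref{P3} applies to $E=E_k$ once $\Lambda$ is large in terms of $K$.

{\it Concentration.} Let $v=e^{k\cdot x}U$, let $o$ be the center of $E$, and let $\omega\in RE^\circ$. The measure $\nu_{k+\omega}$ is proportional to $e^{\omega\cdot(x-o)/K}\nu_k$. In the coordinates $z$, the measure $\nu_k$ has mean zero and exponential tails. Hence, for $K\gg R^2$,
$$\Pi(k+\omega)-\Pi(k)-\omega\cdot o=K\log\int e^{\omega\cdot(x-o)/K}d\nu_k\lesssim R^2/K\le1 .$$
For the same reason the means and covariances of the two measures differ by $O(R/K)$ in these coordinates. Thus $E_{k+\omega}^\circ$ and $E^\circ$ are comparable, and $E_{k+\omega}/16\subset E/4$. By Proposition \ref{P3}(c) and the remark preceding \eqref{3.4}, we have $\|\cdot\|_{E,k}\lesssim R\|\cdot\|_{E_{k+\omega},k+\omega}$. The inequality $\mathcal J(k+\omega)\le2\mathcal J(k)$ now gives
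\begin{equation}\label{4.4}
\|e^{\pm Rz_i}v\|\lesssim R\|v\|,\qquad i=1,\dots,n .
\end{equation}

Let $\chi_0\in C_0^\infty(E/16)$ be equal to $1$ on $E/32$. Write $1-\chi_0=\sum_{i,\pm}\chi_i^\pm(z)$, where $\chi_i^\pm$ is smooth, has bounded derivatives and is supported in $\{\pm z_i\ge c(1+|z|)\}$, $c=c(n)>0$. Each Schwartz seminorm of $\chi_i^\pm e^{\mp Rz_i}$ is exponentially small as $R\to\infty$. By \eqref{3.4} and \eqref{4.4},
$$\|(1-\chi_0)v\|\lesssim R^{-1}\|v\| .$$
Apply Proposition \ref{P3}(b) to $\chi_0v$ and Proposition \ref{P3}(a) to $(1-\chi_0)v$. For $R$ large we obtain $w$, supported in $E/8$ and with $\|w\|=1$, such that
\begin{equation}\label{4.5}
\|v\|\lesssim|\mathcal B(v,w)|=\Big|\int e^{k\cdot x}\big((f_0+f_1)w-f_2\cdot D^+w\big)dx\Big| .
\end{equation}

{\it The lower order terms.} By \eqref{4.2} we have $W\gtrsim|k|/\ell_n\ge\tau^{3/2}/C$, and hence $|\zeta|^2\le C\tau^{1/2}W$. Thus $\|f\|_2\le C\tau^{-3/4}\|f\|$ and $\|D^\pm f\|_2\le C\tau^{1/4}\|f\|$ for all $f\in H^1$. The contribution of $f_0$ to \eqref{4.5} is therefore at most
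$$C\big((\lambda/\tau)^{3/2}+(\lambda/\tau)^{1/2}\big)\|v\|,$$
and it is absorbed when $\tau/\lambda$ is large. Since $e^{k\cdot x-\Pi(k)}\le\tau^Ce^{\tau\psi}$ on $B$, the remaining terms bound $\mathcal J(k)$ by the right-hand side of \eqref{4.1}. In view of \eqref{4.3}, this proves the theorem.
\eproof

\section{A maximum principle with radial weights}

We return to $X$. In this section and the next one, balls and cubes in a chart are Euclidean unless stated otherwise.

\begin{prop}\label{P5}
For every $0<\beta\le1/2$ there are $\varepsilon_\beta,C_\beta>0$, depending only on $n$ and $\beta$, with the following property. Let $x_0,y\in\R^n$, $s=|y-x_0|>0$, and let $u$ satisfy \eqref{1.1} in a ball $B(y,\beta s)$ contained in an $\varepsilon_\beta$-chart. Put $\varphi(x)=\beta^{-1}(|x-x_0|/s)^{-\beta}$. Then for $\tau\ge C_\beta(1+s\lambda)$,
\begin{equation}\label{5.1}
|u(y)|e^{\tau\varphi(y)}\le\frac12\sup_{B(y,\beta s)}|u|e^{\tau\varphi}.
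\end{equation}
\end{prop}

{\it Proof.} We make $\varphi$ convex by a conformal change of variables. Let $b=4/(2+\beta)$, let $O$ be an orthogonal matrix with $sOe_n=y-x_0$, and set
$$x(z)=x_0+sO\Psi(z),\qquad\Psi(z)=(1-b)e_n+b^2\frac{z+be_n}{|z+be_n|^2}.$$
Then $x(0)=y$. Writing $z=(z',z_n)$ we have
$$|\Psi(z)|^2=1-2z_n+(2+\beta/2)z_n^2-(\beta/2)|z'|^2+O(|z|^3),$$
and hence $\varphi(x(z))=\beta^{-1}+z_n+\beta|z|^2/4+O(|z|^3)$. Fix $\rho$ much smaller than $\beta$ such that $\psi_0=\varphi(x(z))-\beta|z|^2/8$ is convex on $B_\rho$ and $|\nabla\psi_0-e_n|\le1/4$ there.

The matrix $x'(z)$ is a positive multiple of an orthogonal matrix $O(z)$. With $\varepsilon=\varepsilon_\beta$ and a large $C_1=C_1(n)$, put
$$\widetilde g=O(z)^Tg(x(z))O(z),\qquad\widetilde H=\frac{H(x(z))}s,\qquad\widetilde F=\frac{F(x(z))-F(y)}s+C_1\varepsilon|z|^2 .$$
We check that these satisfy \eqref{3.1}--\eqref{3.3} with $C_0=C_0(n)$. The functions $F$ and $F\pm H_\nu$ are suprema of affine functions with slopes $O(\varepsilon)$, which gives \eqref{3.1}. Condition \eqref{3.2} follows from Proposition \ref{P2}(ii).

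For \eqref{3.3}, let $E$ be $h$-flat for $\widetilde F$, with center $z_0$ and largest semi-axis $\ell$, so that $\varepsilon\ell^2\le h$. On $E$ the map $x(z)$ differs by $O(s\ell^2)$ from its tangent affine map $T$ at $z_0$. Let $S=T(E)+B_{Cs\ell^2}$. For suitable $C$ we have $x(E/4)\subset S/4$, and $S\subset B(y,\beta s)$ because $\rho$ is small. Since $|\nabla F|\le\varepsilon$, the set $S$ is $O(sh)$-flat for $F$. Proposition \ref{P2}(iii) gives \eqref{3.3} with $O(z_0)$ in place of $O(z)$ in the definition of $\widetilde g$. Since $g=I+O(\varepsilon)$ and both matrices are orthogonal, this replacement changes $|v|_{\widetilde g}$ by $O(\varepsilon\ell|v|)=O(h)$. So \eqref{3.3} holds.

The pull-back of $g$ is a smooth scalar multiple of $\widetilde g$. Hence $\widetilde u=u(x(z))$ satisfies \eqref{1.1} for the metric $\widetilde g$, with $\lambda$ replaced by $C(1+s\lambda)$. Put $\psi=\psi_0+\Lambda\widetilde F$. If $\varepsilon$ is small, $\psi$ satisfies the assumptions of Theorem \ref{T4}, and
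$$\psi(0)=\varphi(y),\qquad\psi(z)\le\varphi(x(z))-\beta\rho^2/200\quad\mbox{for }|z|\ge\rho/4 .$$
Apply Theorem \ref{T4} to $U=\chi\widetilde u$, where $\chi\in C_0^\infty(B_{\rho/2})$ equals $1$ on $B_{\rho/4}$. The terms $f_1,f_2$ are supported in ${\rm supp}\,\nabla\chi$ and bounded by $C\tau(|\widetilde u|+|\nabla\widetilde u|)$. On balls of radius $1/\tau$ the weights vary by bounded factors, and Caccioppoli's inequality and the local $L^2$--$L^\infty$ estimate hold for $\widetilde u$ with uniform constants. We use the former on the right of \eqref{4.1} and the latter, at $z=0$, on the left. This gives \eqref{5.1} with $\tau^Ce^{-\beta\rho^2\tau/200}$ in place of $1/2$.
\eproof

\begin{corol}\label{C5}
Let $u$ satisfy \eqref{1.1} and $|u|\le1$ in an $\varepsilon_{1/2}$-chart $B_{r_0}$. Put $r_1=r_0/100$ and suppose that $\sup_{B_{r_1}}|u|\ge e^{-N}$. Then, with $C=C(n,r_0)$,
\begin{equation}\label{5.2}
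\sup_{B(x_0,t)}|u|\ge\exp\big(-C(\lambda+N)t^{-1/2}\big),\qquad x_0\in B_{2r_1},\quad0<t\le r_1 .
\end{equation}
\end{corol}

{\it Proof.} There is $x_1$ with $|x_1-x_0|\le3r_1$ and $|u(x_1)|\ge e^{-N}$. We may assume that $|x_1-x_0|\ge t$. Let $\tau=C(\lambda+N)$, and let $y$ be a maximum point of $|u|\exp(\tau|x-x_0|^{-1/2})$ on the annulus $t/2\le|x-x_0|\le30r_1$. By Proposition \ref{P5} with $\beta=1/2$, either $|y-x_0|<t$ or $|y-x_0|>20r_1$. For large $C$, comparison with the value at $x_1$ excludes the second case. In the first case the same comparison gives \eqref{5.2}.
\eproof

\section{Proof of Theorem \ref{T1}}

Cubes are closed, and $\ell(Q)$ is the side of $Q$. Put $\kappa=2\sqrt n$, and let $Q^*$ be the open $2\kappa\ell(Q)$-neighbourhood of $Q$. For a function $w$ set
$$M_x(r)=\sup_{|y-x|\le r}w(y),\qquad N_w(Q)=\sup_{x\in Q}\big(M_x(2\kappa\ell(Q))-M_x(\kappa\ell(Q))\big).$$
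We write $N(Q)$ when $w=\log|u|$. A cube is {\it $\varepsilon$-admissible} if $\lambda\ell(Q)\le\varepsilon$ and $\overline{Q^*}$ lies in an $\varepsilon$-chart in which $u$ satisfies \eqref{1.1}. We treat separately the cubes with large and with bounded $N(Q)$.

For an open set $\mathcal D\subset\R^n$, let $\mathcal M(\mathcal D)$ be the class of upper semicontinuous functions $w:\mathcal D\to[-\infty,\infty)$ such that
\begin{equation}\label{6.1}
\max_{\overline{\mathcal G}}\big(w-t\log|x-x_0|\big)=\max_{\partial\mathcal G}\big(w-t\log|x-x_0|\big)
\end{equation}
for all open $\mathcal G\Subset\mathcal D$, all $x_0\notin\overline{\mathcal G}$ and all $t>0$. Taking annuli for $\mathcal G$, we see that $M_x(r)$ is either identically $-\infty$ or a finite convex function of $\log r$.

We write $w_j\to w$ if $\limsup w_j(x_j)\le w(x)$ whenever $x_j\to x$, and $w_j(x_j)\to w(x)$ for some such sequence. This is convergence of hypographs, so every sequence which is locally bounded above has a convergent subsequence. The class $\mathcal M(\mathcal D)$ is closed. If the limit belongs to $\mathcal M(\mathcal D)$, the continuity of $M_x(r)$ in $r$ implies that the suprema of $w_j$ over convergent sequences of balls tend to the corresponding suprema of $w$.

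Let $Q_0$ be the unit cube. Let $\mathcal K$ be the set of $w\in\mathcal M(Q_0^*)$ such that
$$w\le2,\qquad M_x(\kappa)\ge-1,\qquad M_x(r)\le M_x(\kappa)+1\quad(x\in Q_0,\ r<2\kappa).$$
This set is compact. For $w\in\mathcal K$, the slope of $M_x$ with respect to $\log_2r$ is at most $1$ for $r\le\kappa$. Hence $N_w(Q')\le1$ for all proper dyadic subcubes $Q'$ of $Q_0$.

\begin{lemma}\label{L61}
There are $0<c_1<1$ and $L$, depending only on $n$, such that for every $w\in\mathcal K$ the cube $Q_0$ has a partition into dyadic cubes $Q'$ with $2^{-L}\le\ell(Q')\le1/2$ and
$$\sum_{N_w(Q')>1-c_1}\ell(Q')^{n-1}\le\frac18 .$$
\end{lemma}

{\it Proof.} Let $S$ be the compact set of points $x\in Q_0$ for which $M_x(r)-\log_2r$ is constant on $(0,\kappa]$. We claim that $\Hm(S)=0$.

Suppose not. By the density theorem for Hausdorff content, there are $x\in S$ and $r_j\to0$ such that the sets $r_j^{-1}(S-x)\cap\overline{B_1}$ have $(n-1)$-dimensional content bounded below. Along a subsequence they converge to a compact set $S'$. Content is upper semicontinuous under this convergence, so $\Hm(S')>0$. We may also assume that $w(x+r_j\,\cdot)-\log_2r_j\to w'\in\mathcal M(\R^n)$. For $w'$ and $y\in S'$, the function $M_y(r)-\log_2r$ is a finite constant on $(0,\infty)$. Since $M_y(r)\le M_{y'}(r+|y-y'|)$, the limit $a$ of $M_y(r)-\log_2r$ as $r\to\infty$ exists and is the same for all $y\in\R^n$. By convexity,
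\begin{equation}\label{6.2}
M_y(r)\ge\log_2r+a\quad\mbox{for all }y\in\R^n,\quad\mbox{with equality for }y\in S' .
\end{equation}

Suppose that $S'$ contains $n+1$ affinely independent points $y_i$, with barycenter $y$. For some $c>0$ and all large $r$, the balls $\overline B(y_i,r)$ cover $\overline B(y,r+c)$. This contradicts \eqref{6.2}. So $S'$ lies in a hyperplane. We may suppose that this is $\{y_n=0\}$ and that $0\in S'$ is a density point of $S'$ in it. By \eqref{6.2} we have $w'\le\log_2{\rm dist}(\cdot,S')+a$. A second blow-up, at $0$, gives $w''\in\mathcal M(\R^n)$ with $M_0(1)=a$ and $w''\le\log_2|y_n|+a$. Apply \eqref{6.1} with $x_0=\mp e_n$ and $\mathcal G=\{\pm y_n>0\}\cap B(x_0,r)$, and let $t\to\infty$. We get $w''=-\infty$ in $\mathcal G$ for every $r$. This contradiction proves the claim.

We can thus cover a neighbourhood of $S$ in $Q_0$ by finitely many non-overlapping dyadic cubes with $\sum\ell(Q')^{n-1}\le1/8$. On the closure of the rest of $Q_0$, the continuous functions $M_x(2r)-M_x(r)$ decrease, as $r\to0$, to limits smaller than $1$. So the rest can be divided into finitely many dyadic cubes with $N_w(Q')<1$. Each $N_w(Q')$ is continuous in $w$, and the compactness of $\mathcal K$ gives uniform $c_1$ and $L$.
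\eproof

\begin{lemma}\label{L62}
For every $\vartheta>0$ there are $\varepsilon>0$ and $N_0\ge1$ with the following property. Every $\varepsilon$-admissible cube $Q$ with $N_0\le N(Q)<\infty$ has a partition into dyadic subcubes $Q'$ such that $\ell(Q')\ge2^{-L}\ell(Q)$, $N(Q')\le(1+\vartheta)N(Q)$, and
$$\sum_{N(Q')>(1-c_1/2)N(Q)}\ell(Q')^{n-1}\le\frac18\,\ell(Q)^{n-1}.$$
\end{lemma}

{\it Proof.} Otherwise there are counterexamples $u_j,Q_j$, possibly on different spaces, with $\varepsilon_j\to0$ and $N_j=N(Q_j)\to\infty$. Rescale $Q_j$ to $Q_0$, and normalize $u_j$ so that $\sup|u_j|=1$ on the concentric ball of radius $\kappa$. The functions $w_j=N_j^{-1}\log|u_j|$ satisfy the three inequalities defining $\mathcal K$. We may assume that $w_j\to w$.

Fix $\mathcal G,x_0,t$ as in \eqref{6.1} and a small $\beta>0$. For large $j$, Proposition \ref{P5} shows that the maximum over $\overline{\mathcal G}$ of
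$$w_j+t\beta^{-1}(|x-x_0|^{-\beta}-1)$$
is attained within distance $O(\beta)$ of $\partial\mathcal G$. Letting $j\to\infty$ and then $\beta\to0$ we obtain \eqref{6.1}. Thus $w\in\mathcal K$, and $N_{w_j}(Q')\to N_w(Q')$ for each proper dyadic subcube $Q'$. The partition given by Lemma \ref{L61} therefore has the required properties for large $j$, a contradiction.
\eproof

For bounded $N(Q)$ we need a consequence of Bochner's inequality. If $u\in W^{1,2}$ and $\Delta u\in L^2$ on a metric ball $B(x,2r)\subset X$, $r\le1$, then $q=|\nabla u|$ belongs to $W^{1,2}(B(x,r))$ and
\begin{equation}\label{6.3}
\int_{B(x,r)}|\nabla q|^2\le C(n)\int_{B(x,2r)}\left(|\Delta u|^2+r^{-2}q^2+r^{-4}u^2\right).
\end{equation}
Indeed, $X$ is an ${\rm RCD}(1-n,n)$ space (\cite{P2}, \cite{ZZ}). So $\int|\nabla|\nabla f||^2\le\int(|\Delta f|^2+(n-1)|\nabla f|^2)$ for $f$ in the domain of $\Delta$ (see \cite[Section 3.3]{G}, \cite{DGP}). One applies this to $f=\chi u$, where $\chi$ is a cut-off function with $r|\nabla\chi|+r^2|\Delta\chi|\le C(n)$, as in \cite[Lemma 3.1]{MN}.

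\begin{lemma}\label{L63}
There is $\varepsilon_*=\varepsilon_*(n)>0$ with the following property. Let $u$ satisfy \eqref{1.1} in a ball $B(x_0,20r)$ contained in an $\varepsilon_*$-chart, with $r\lambda\le\varepsilon_*$. Suppose that $|u-e\cdot(x-x_0)|\le\varepsilon_*r|e|$ in this ball for some vector $e\neq0$. Then $Z(u)\cap B(x_0,r)$ is rectifiable and has measure at most $C(n)r^{n-1}$.
\end{lemma}

{\it Proof.} Normalize so that $x_0=0$ and $r=|e|=1$. The matrix $A=(\det g)^{1/2}g^{-1}$ satisfies $|A-I|\le C\varepsilon_*$, and $|\dv(A\nabla u)|\le C\varepsilon_*(1+|\nabla u|)$. Let $\vartheta=\vartheta(n)$ be small. We claim that, if $\varepsilon_*$ is small enough, then for all $y\in B_{10}$ and $0<t\le1$ there is an affine function $l$ with
\begin{equation}\label{6.4}
\sup_{B(y,t)}|u-l|\le\vartheta t|\nabla l|,\qquad|\nabla l|\ge t^{1/2}.
\end{equation}

After decreasing $\vartheta$, it is enough to prove this for $t=\theta^j$, with a small $\theta=\theta(n)\le 1/4$. It holds for $j=0$. If it holds for $t$, then $f=(u-l)(y+t\,\cdot)/(t|\nabla l|)$ is bounded by $\vartheta$ in $B_1$ and solves $\dv(A\nabla f)=f_1+\dv f_2$, with $|f_1|\le C\varepsilon_*(1+|\nabla f|)$ and $|f_2|\le C\varepsilon_*$. By De Giorgi's estimate and compactness, $f$ is uniformly within $o(1)$ of a harmonic function on $B_{1/2}$ as $\varepsilon_*\to0$. So there is an affine function of slope at most $C\vartheta\le1/2$ which approximates $f$ on $B_\theta$ within $C\theta^2\vartheta+o(1)\le\theta\vartheta/2$. This gives \eqref{6.4} for $\theta t$ and proves the claim.

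By \eqref{6.4} and Caccioppoli's inequality, the mean of $|\nabla u-\nabla l|^2$ over $B(y,t/2)$ is at most $C\vartheta^2|\nabla l|^2$. Put $q=|\nabla u|_g$ and let $\epsilon>0$. On every small cube in $B_9$, the function $\log(q+\epsilon)$ is then within $C\vartheta^{1/2}$ of a constant outside a set of relative measure $C\vartheta$. By the John--Str\"omberg theorem \cite{St}, its BMO norm on such cubes is at most $C\vartheta^{1/2}$. At unit scale $|\nabla l|$ is comparable to $1$. The John--Nirenberg inequality, with $\epsilon\to0$, gives $\int_{B_2}q^{-2}\le C$. Also, \eqref{6.3} gives $\int_{B_2}(|\nabla q|^2+|\Delta u|^2)\le C$.

Let $u_t=\min(u_+/t,1)$, and let $0\le\chi\in C_0^\infty(B_2)$ be equal to $1$ on $B_1$. We test $\Delta u$ against $\chi u_t/(q+\epsilon)$ and let $\epsilon\to0$. With norms and integrals taken with respect to $g$, we obtain
$$\int\chi|\nabla u_t|\le\int|\nabla\chi|+\int\chi\,\frac{|\Delta u|+|\nabla q|}q\le C .$$
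Letting $t\to0$ we see that $\{u>0\}$ has perimeter at most $C$ in $B_1$. If $u(y)=0$, then by \eqref{6.4} both $\{u>0\}$ and $\{u<0\}$ fill a fixed fraction of every ball $B(y,t)$. Thus $Z(u)\cap B_1$ lies in the essential boundary of $\{u>0\}$. By the theorems of De Giorgi and Federer \cite[Section 3.5]{AFP}, the essential boundary is rectifiable and its measure equals the perimeter.
\eproof

\begin{lemma}\label{L64}
For every $N_0$ there is $N_1\ge N_0$ such that for every $\vartheta>0$ there are $\varepsilon,C>0$ with the following property. Every $\varepsilon$-admissible cube $Q$ with $N(Q)\le2N_0$ contains finitely many dyadic subcubes $Q'$ such that
$$N(Q')\le N_1,\qquad\sum\ell(Q')^{n-1}\le\vartheta\,\ell(Q)^{n-1},$$
and $(Z(u)\cap Q)\setminus\bigcup Q'$ is rectifiable and has measure at most $C\ell(Q)^{n-1}$.
\end{lemma}

{\it Proof.} Consider the harmonic functions $f$ on $Q_0^*$ such that $|f|\le e^{4N_0}$ and $\sup|f|=1$ on the concentric ball of radius $\kappa$. By the Euclidean three-sphere theorem there is $N_1$ such that $N_{\log|f|}(Q')\le N_1-1$ for all these $f$ and all proper dyadic subcubes $Q'$ of $Q_0$.

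Suppose that the lemma fails for this $N_1$ and some $\vartheta<1$. Take counterexamples with $\varepsilon_j\to0$ and $C_j\to\infty$, normalized as in the proof of Lemma \ref{L62}. By De Giorgi's estimate, a subsequence of $u_j$ converges locally uniformly to a function $f$ as above. The set $\{f=0,\ \nabla f=0\}$ has dimension at most $n-2$. Cover a neighbourhood of it in $Q_0$ by finitely many dyadic cubes with $\sum\ell(Q')^{n-1}\le\vartheta$. The other zeros of $f$ in $Q_0$ are covered by finitely many balls $B(x_i,r_i)$, with $f(x_i)=0$ and $\nabla f(x_i)\neq0$, such that $B(x_i,20r_i)\Subset Q_0^*$ and
$$|f-\nabla f(x_i)\cdot(x-x_i)|\le\tfrac12\varepsilon_*r_i|\nabla f(x_i)|\quad\mbox{in }B(x_i,20r_i).$$
For large $j$ these cubes and balls cover $Z(u_j)\cap Q_0$, the cubes satisfy $N(Q')\le N_1$, and Lemma \ref{L63} applies to the balls. This is a contradiction.
\eproof

We can now prove Theorem \ref{T1}. Choose $\alpha_0$ with $2^L(1-c_1/2)^{\alpha_0}\le1/4$. Apply Lemma \ref{L62} with $\vartheta$ defined by $(1+\vartheta)^{\alpha_0}=2$; this fixes $N_0$. Then apply Lemma \ref{L64} with $\vartheta=\frac12(N_0/N_1)^{\alpha_0}$. Let $\varepsilon\le\varepsilon_{1/2}$ be small enough for both lemmas. Take $\delta,r_0$ from Proposition \ref{P2} and put $c_0=r_1/2$, where $r_1=r_0/100$. All these constants depend only on $n$.

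For an $\varepsilon$-admissible cube with $N(Q)<\infty$ set
$$\mathcal P(Q)=\ell(Q)^{n-1}\max(N(Q),N_0)^{\alpha_0}.$$
Define the children of $Q$ by Lemma \ref{L62} if $N(Q)>2N_0$, and by Lemma \ref{L64} otherwise. They are again $\varepsilon$-admissible. In the first case $\sum\ell(Q')^{n-1}\le2^L\ell(Q)^{n-1}$. So in both cases our choice of constants gives
$$\sum\mathcal P(Q')\le\tfrac12\mathcal P(Q).$$
The part of $Z(u)\cap Q$ outside the children is rectifiable and has measure at most $C\mathcal P(Q)$. We iterate this. The cubes of generation $j$ satisfy $\sum\ell(Q')^{n-1}\le2^{-j}\mathcal P(Q)$, so the points which belong to all generations form an $\Hm$-null set. Therefore $Z(u)\cap Q$ is rectifiable and
\begin{equation}\label{6.5}
\Hm(Z(u)\cap Q)\le2C\,\mathcal P(Q).
\end{equation}

Rescaling $B(p,r)$ to radius $1$ preserves the curvature bound and \eqref{1.1}. So we may assume that $r=1$ and $\sup_{B(p,1)}|u|=1$. The metric ball $B(p,c_0)$ lies in $B_{r_1}$. Cover $B_{r_1}$ by $O(\lambda^n)$ cubes $Q\subset B_{2r_1}$ which are $\varepsilon$-admissible and have side $c(n)/\lambda$. By \eqref{5.2} they satisfy $N(Q)\le C(\lambda+N)\lambda^{1/2}$. Summing \eqref{6.5} we obtain \eqref{1.2} with $\alpha=1+3\alpha_0/2$.
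\eproof

\section{Proof of Corollary \ref{C1} and Theorem \ref{T2}}

We use two properties of the regular points of an Alexandrov space. They are dense \cite{BGP}, and a minimizing geodesic between two of them consists of regular points \cite{P1}. In particular, the regular points of a connected open set $\Omega$ form a connected set.

Let $u$ be as in Corollary \ref{C1} and let $\mathcal O$ be the interior of $Z(u)$. Every $p\in\Omega\cap X_0$ is the center of an $\varepsilon$-chart which is relatively compact in $\Omega$. By Corollary \ref{C5}, if such a point lies in $\overline{\mathcal O}$, then it lies in $\mathcal O$. Hence $\mathcal O$ contains all the regular points of $\Omega$ or none of them. Since $u\not\equiv0$, it is empty. Thus $N$ is finite in every such chart, and the proof of Theorem \ref{T1} shows that $Z(u)$ is rectifiable and has finite measure near $p$. As $X\setminus X_0$ has dimension at most $n-1$, Corollary \ref{C1} follows.

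We turn to Theorem \ref{T2}. Normalize $u$ so that $\sup_X|u|=|u(x_*)|=1$. For a $\delta$-Euclidean ball $B=B(p,r)$, call $B(p,c_0r)$ its core and set
$$\nu(B)=\lambda-\log\sup_{B(p,c_0r)}|u| .$$
Theorem \ref{T1} bounds the nodal measure in the core by $C\nu(B)^\alpha$. If the cores of $B$ and $B'$ have a ball of radius $tr$ in common, then Corollary \ref{C5} gives
\begin{equation}\label{7.1}
\nu(B')\le C(n,t)\,\nu(B).
\end{equation}

If $X=X_0$, we cover $X$ by finitely many cores, independent of $u$. One of them contains $x_*$, and for it $\nu=\lambda$. Since $X$ is connected, \eqref{7.1} gives $\nu\le C_X\lambda$ for all of them. Now \eqref{1.4} follows from Theorem \ref{T1} and \eqref{5.2}.

In the general case we claim that there are $c_2,C>0$, depending only on $n,D,v$, such that for $0<s\le1$:

(a) every ball $B(x,s)$ contains a $\delta$-Euclidean ball with radius in $[c_2s,s]$;

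(b) if $B,B'$ are $\delta$-Euclidean balls with radii in $[c_2s/2,s]$ and centers at distance at most $4s$, then $\nu(B')\le C\nu(B)$.

By the Bishop--Gromov inequality, the unit balls of the rescaled spaces $s^{-1}X$ have volume bounded below. So any sequence of counterexamples, rescaled and pointed at the center of one of the balls, has a subsequence converging to an $n$-dimensional Alexandrov space. A $\delta$-Euclidean ball in the limit is approximated by $\delta$-Euclidean balls of the same radius. The density of the regular points in the limit then gives (a). For (b), choose regular points in the limits of the two cores and join them by a minimizing geodesic. This geodesic is covered by the cores of finitely many $\delta$-Euclidean balls. Lifting them, we link $B$ to $B'$ by a chain of bounded length in which consecutive cores share a ball of radius bounded below. Repeated use of \eqref{7.1} gives (b).

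The doubling and Poincar\'e inequalities on $X$ give a uniform H\"older estimate for $u$ at scale $1/\lambda$. Hence $|u|\ge1/2$ on $B(x_*,c/\lambda)$, and $\nu\le\lambda+1$ for every $\delta$-Euclidean ball inside this ball. Let $B=B(p,r')$ be $\delta$-Euclidean with $r'\ge r$. Using (a) and (b), we go up from scale $c/\lambda$ to scale $1$ at $x_*$, move to $p$ at scale $1$, and go down to $B$. This takes $O(1+D+\log(\lambda/r))$ steps, so
$$\nu(B)\le C(\lambda/r)^{C}.$$
By Vitali's covering lemma and the volume bounds, $X_r$ is covered by $O(r^{-n})$ cores of such balls. Summing the bounds of Theorem \ref{T1} over these cores we obtain \eqref{1.3}.
\eproof

\end{document}
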